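\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,mathtools,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Assumption}{H.\!\!}
\theoremstyle{remark}
\newtheorem{Remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\ol}{\overline}
\newcommand{\ul}{\underline}

\begin{document}

\title{Accuracy of monotone schemes and feedback relaxed controls\\ for uniformly elliptic Bellman equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent\textbf{Abstract.}
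This paper shows that monotone schemes for uniformly elliptic Hamilton--Jacobi--Bellman equations on bounded domains converge, up to a logarithm, at the order of their truncation error, although the solution need not have third derivatives. First-order schemes have error $O(h)$ and second-order schemes have error $O(h^2\log(1/h))$ in the maximum norm. The diffusion may depend on both the state and the control, and the mesh may be unstructured. The best explicit rate known to us in this setting is Krylov's $O(h^{2/3})$ for a class of finite difference schemes. We regularize the control problem by an exploration reward, treat the scheme as a perturbed model, and bound the loss of the pre-computed feedback relaxed control in that model uniformly in the exploration parameter $\eps$. For $\eps>0$ we further obtain the error $O(h^2\log(2/\eps))$, together with first-order mean-square convergence of the computed feedback controls.

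\section{Introduction}

In this paper, we determine, up to a logarithmic factor, the rate at which monotone schemes approximate the value function of a non-degenerate stochastic exit time problem. We shall also estimate the error of the associated feedback relaxed controls.

Let us describe the question. The value function of such a problem solves a Hamilton--Jacobi--Bellman (HJB) equation
\begin{equation}\label{eq:hjb}
\max_{1\le k\le K}(\cL_ku+f_k)=0\quad\text{in }\cO,\qquad u=g\quad\text{on }\p\cO,
\end{equation}
where the $\cL_k$ are linear elliptic operators. A monotone scheme replaces each $\cL_k$ by the generator of a Markov chain with jumps of length at most $h$ \cite{KD}. On smooth functions this produces a truncation error $O(h^p)$, usually with $p=1$ or $p=2$. For a linear equation with smooth data, the discrete maximum principle turns the truncation error into an error bound of the same order. For \eqref{eq:hjb} this argument fails, because $u$ need not belong to $C^3$ even if the data are smooth; the equation $\Delta u+\max(x_1,-x_1)=0$ is an example. The Evans--Krylov theorem only yields $u\in C^{2,\beta}$, and hence the rate $h^\beta$, for some small $\beta>0$.

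Convergence of monotone schemes was established in \cite{BS,KT}, and their true rate has been a long-standing question; see the survey \cite{NSZ}. Krylov \cite{K97,K00} obtained the first general rates by shaking the coefficients and mollifying. For possibly degenerate equations, he reached the order $1/2$ for finite difference schemes of a special form \cite{K05}, and sharper bounds are available for constant coefficients \cite{DK}. For general monotone schemes, Barles and Jakobsen \cite{BJ} used switching systems; for standard finite differences their bounds have order $1/2$ on one side and $1/5$ on the other. Under uniform ellipticity, Caffarelli and Souganidis \cite{CSo} proved a small algebraic rate without any convexity. The work closest to ours is \cite{K14}, where Krylov proved the order $2/3$ for finite difference approximations of uniformly elliptic Bellman equations with variable coefficients in smooth bounded domains. We know of no better explicit rate for such equations.

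In this work, we shall prove that every monotone scheme of order $p$ satisfies
\begin{equation}\label{eq:intro}
|u_h-u|\le Ch\quad\text{if }p=1,\qquad\qquad |u_h-u|\le Ch^2\log(1/h)\quad\text{if }p=2,
\end{equation}
provided the coefficients are in $C^{p,\theta}$, which is the usual hypothesis for linear equations (Theorem \ref{thm:main}). The constant does not depend on $K$, and the weights of the scheme need no regularity. The powers of $h$ in \eqref{eq:intro} are optimal. We do not know whether the logarithm is necessary, and our results do not cover degenerate equations.

We use the relaxed control regularization of Reisinger and Zhang \cite{RZ}, which builds on \cite{WZZ}. They randomize the actions and add an exploration reward with weight $\eps$. This smooths the maximum in \eqref{eq:hjb}, preserves the $C^{2,\beta}$ bound, and yields a H\"older continuous optimal feedback $\lambda^\eps$. They then use Schauder theory to estimate, in $C^{2,\beta}$, the loss caused by using a pre-computed relaxed control in a perturbed model. Our estimates resemble theirs on two levels. Globally, the perturbed model is the Markov chain and the pre-computed control is $\lambda^\eps$. Locally, we freeze a relaxed control at a point and estimate its loss on each dyadic ball around that point.

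There are two obstacles. First, the stability constants in \cite{RZ} grow like a large power of $1/\eps$, so that balancing them against the bias $O(\eps)$ gives only a small rate. We use instead the nonnegative function $G^\mu$ which measures how far a relaxed action $\mu$ is from attaining the maximum in the equation. The derivatives of a mollification of the value function are bounded by averages of $G^\mu$ over larger balls (Lemma \ref{lem:moll}). The same averages appear, with a favourable sign, when coarser mollifications are inserted into the equation. A mixture of mollifications over all scales, with heavy-tailed weights, therefore absorbs its own truncation error (Proposition \ref{prop:mix}).

Second, mollification produces only supersolutions, which is the reason for the asymmetric bounds in \cite{BJ}. We show that, for a frozen control, a $C^{2,\beta}$ estimate of the loss holds uniformly in $\eps$ (Proposition \ref{prop:stab}). For $\mu=\lambda^\eps(x)$, the averages of $G^\mu$ then decay at small scales, and an extrapolation of the mixture is a subsolution.

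The smoothing of the maximum has two further consequences. It replaces $\log(1/h)$ in \eqref{eq:intro} by $\log(2/\eps)$ (Theorem \ref{thm:eps}), and it makes the computed feedback converge to $\lambda^\eps$ at first order (Theorem \ref{thm:feedback}).

Several tools come from elsewhere. The use of mollified solutions as supersolutions of a scheme is due to Krylov \cite{K97}. Comparison with simpler equations on dyadic balls is the method of Safonov \cite{Saf} and Caffarelli \cite{CC}, which we use in the telescoping form of Wang \cite{W}. The idea of exploiting the sign of each linear operator, applied to a solution of a convex equation, appears in the work of Caffarelli and Silvestre \cite{CSi}.

The remaining sections are arranged as follows. Section \ref{sec:set} states the assumptions, and Section \ref{sec:relax} regularizes the equation and the scheme. Section \ref{sec:local} contains the local estimates. We prove \eqref{eq:intro} in Section \ref{sec:uniform} and treat a fixed exploration parameter in Section \ref{sec:fixed}. Three technical lemmas are proved in Appendix \ref{app}.

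\section{Exit time problem and monotone schemes}\label{sec:set}

In this section, we specify the equations and the schemes under consideration. We write $|\cdot|_{j;D}$ and $|\cdot|_{j,\theta;D}$ for the norms of $C^j(\ol D)$ and $C^{j,\theta}(\ol D)$, and $[\cdot]_{\theta;D}$ for the H\"older seminorm. We denote by $B_r(x)$ the open ball, by $\Delta_K$ the probability simplex in $\R^K$, and by $d(x)$ the distance from $x$ to $\p\cO$. A number is called dyadic if it equals $2^{-j}$ for an integer $j\ge0$. The operators in \eqref{eq:hjb} are
\[
\cL_k\phi=a_k:D^2\phi+b_k\cdot D\phi-c_k\phi,\qquad k=1,\dots,K.
\]

\begin{Assumption}\label{H1}
Let $n\ge2$, $p\in\{1,2\}$, $\theta\in(0,1)$, $\nu>0$ and $\Lambda\ge1$. The set $\cO\subset\R^n$ is a bounded domain with $C^{2,\theta}$ boundary, and $|g|_{2,\theta;\cO}\le\Lambda$. For every $k$, the matrix $a_k$ is symmetric, $a_k\ge\nu I_n$, $c_k\ge0$, and the $C^{p,\theta}(\R^n)$ norms of $a_k,b_k,c_k,f_k$ are at most $\Lambda$.
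\end{Assumption}

Under (H.\ref{H1}), problem \eqref{eq:hjb} has a unique classical solution $u$. It is the value function for the dynamics $dX_t=b_{\alpha_t}(X_t)\,dt+(2a_{\alpha_t}(X_t))^{1/2}dW_t$ stopped on $\p\cO$, with discount rate $c$, running reward $f$ and exit reward $g$; see \cite[Theorems 2.1 and 2.2]{RZ}.

\begin{Assumption}\label{H2}
The interior nodes $\cO_h\subset\cO$ and the boundary nodes $\p\cO_h\subset\{x\in\ol\cO\mid d(x)\le\Lambda h^p\}$ form disjoint finite sets with union $\ol\cO_h$. For $x\in\cO_h$,
\[
\cL_k^h\phi(x)=\sum_{y\in\ol\cO_h,\ |y-x|\le h}\pi_k(x,y)\big(\phi(y)-\phi(x)\big)-c_k(x)\phi(x),\qquad \pi_k(x,y)\ge0 .
\]
For all $k$, all $x\in\cO_h$ and all smooth $\phi$,
\begin{align}
|\cL_k^h\phi(x)-\cL_k\phi(x)|&\le\Lambda h|\phi|_{3;B_h(x)},\label{eq:cons1}\\
|\cL_k^h\phi(x)-\cL_k\phi(x)|&\le\Lambda h^p|\phi|_{p+2;B_h(x)}\qquad\text{if }d(x)\ge\Lambda h.\label{eq:consp}
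\end{align}
\end{Assumption}

The scheme for \eqref{eq:hjb} reads
\begin{equation}\label{eq:scheme}
\max_{1\le k\le K}(\cL_k^hu_h+f_k)=0\quad\text{in }\cO_h,\qquad u_h=g\quad\text{on }\p\cO_h .
\end{equation}

\begin{Remark}
Such schemes exist for every equation satisfying (H.\ref{H1}), after enlarging $\Lambda$. By \cite{MW}, there is a finite set $E\subset\mathbb Z^n$ such that $a_k(x)=\sum_{e\in E}a_k^e(x)ee^T$ with bounded weights $a_k^e\ge0$, and with $a^e_k\ge\nu/2$ for the coordinate vectors. On a lattice of spacing $h/\max_E|e|$, discretize $\p_e^2$ and $b_k\cdot D$ by central differences, and shorten every arm of the stencil at the first point where it meets $\p\cO$, as in \cite{SW}. For small $h$ this gives (H.\ref{H2}) with $p=2$. Using upwind differences, or imposing $u_h=g$ at all lattice points within distance $h$ of $\p\cO$, gives (H.\ref{H2}) with $p=1$.
\end{Remark}

Unless stated otherwise, $C$, $c$ and $h_0$ denote positive constants which depend only on $n,\nu,\Lambda,\theta$ and $\cO$, and which may change from line to line. We always assume $h\le h_0\le1/4$. The next lemma, proved in Appendix \ref{appendix}, provides a barrier which tolerates large residuals near the boundary.

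\begin{Lemma}\label{lem:barrier}
Suppose (H.\ref{H1}) and (H.\ref{H2}) hold, and let $\gamma\in(0,1)$. With $C$ and $h_0$ depending also on $\gamma$, there is $\psi:\ol\cO_h\to[0,C]$ such that $\cL_k^h\psi\le-(h+d)^{\gamma-2}$ in $\cO_h$ for all $k$. Moreover, if $\mu:\cO_h\to\Delta_K$, $\sum_k\mu_k\cL_k^h\phi\ge0$ in $\cO_h$ and $\phi\le0$ on $\p\cO_h$, then $\phi\le0$ on $\ol\cO_h$.
\end{Lemma}

\section{Relaxation of the equation and of the scheme}\label{sec:relax}

In this section, we recall the regularization of \cite{RZ}, apply it to \eqref{eq:scheme}, and reduce the error analysis to the construction of two test functions.

\begin{Assumption}\label{H3}
The function $H\in C^2(\R^K)$ is convex and satisfies $H(z)-c_0\le\max_kz_k\le H(z)$ for all $z$ and some $c_0\ge1$. The exploration reward function is $\rho(\mu)=\sup_{z}(\mu^Tz-H(z))$.
\end{Assumption}

The standard example is $H(z)=\log\sum_ke^{z_k}$, for which $\rho(\mu)=\sum_k\mu_k\log\mu_k$. Put $H_\eps(z)=\eps H(z/\eps)$ for $\eps>0$, and $H_0(z)=\max_kz_k$. By \cite[Lemma 3.2]{RZ}, $\rho$ is continuous on $\Delta_K$ with values in $[-c_0,0]$, and
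\begin{equation}\label{eq:dual}
H_\eps(z)=\max_{\mu\in\Delta_K}\big(\mu^Tz-\eps\rho(\mu)\big).
\end{equation}
For $\eps>0$ the unique maximizer is $\nabla H_\eps(z)$. With $\bL=(\cL_k)_k$, $\bL^h=(\cL_k^h)_k$ and $\bff=(f_k)_k$, the regularized problems are
\begin{alignat}{2}
H_\eps(\bL u^\eps+\bff)&=0\quad\text{in }\cO,&\qquad u^\eps&=g\quad\text{on }\p\cO,\label{eq:hjbeps}\\
H_\eps(\bL^hu_h^\eps+\bff)&=0\quad\text{in }\cO_h,&\qquad u_h^\eps&=g\quad\text{on }\p\cO_h.\label{eq:schemeeps}
\end{alignat}

\begin{Proposition}[{\cite[Proposition 3.3 and Theorems 3.4, 3.5, 6.1]{RZ}}]\label{prop:RZ}
Suppose (H.\ref{H1}) and (H.\ref{H3}) hold, and let $0<\eps\le1/c_0$. There is $\beta\in(0,\theta]$, depending only on $n,\nu,\Lambda,\theta$, such that \eqref{eq:hjbeps} has a unique classical solution, and
\[
|u^\eps|_{2,\beta;\cO}\le C,\qquad 0\le u^\eps-u\le Cc_0\eps .
\]
The function $\lambda^\eps=\nabla H_\eps(\bL u^\eps+\bff)$ belongs to $C^\beta(\ol\cO,\Delta_K)$ and is an optimal feedback control of the relaxed exit time problem.
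\end{Proposition}

For $\mu\in\Delta_K$ we use the notation
\[
\cL^\mu=\mu^T\bL,\qquad f^\mu=\mu^T\bff-\eps\rho(\mu),\qquad \cS^\mu[\phi]=\mu^T\bL^h\phi+f^\mu ,
\]
and we denote the coefficients of $\cL^\mu$ by $a^\mu,b^\mu,c^\mu$. Note that $\cS^\mu$ is affine in $\phi$. The reward $u_h^{\eps,\mu}$ of a feedback $\mu:\cO_h\to\Delta_K$ in the discrete model is defined by
\[
\cS^{\mu(x)}[u_h^{\eps,\mu}](x)=0\quad\text{for }x\in\cO_h,\qquad u_h^{\eps,\mu}=g\quad\text{on }\p\cO_h .
\]
We write $\ul u_h^\eps$ for the reward of the pre-computed feedback $\mu=\lambda^\eps$. The following standard fact is proved in Appendix \ref{appendix}.

\begin{Lemma}\label{lem:wp}
Suppose (H.\ref{H1})--(H.\ref{H3}) hold and $\eps\ge0$. Every $u_h^{\eps,\mu}$ is well defined, and \eqref{eq:schemeeps} has the unique solution $u_h^\eps=\max_\mu u_h^{\eps,\mu}$. Moreover, $u_h=u_h^0$ satisfies $0\le u_h^\eps-u_h\le Cc_0\eps$.
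\end{Lemma}

\begin{Lemma}\label{lem:compare}
Suppose (H.\ref{H1})--(H.\ref{H3}) hold. Let $0<\eps\le1/c_0$, $\gamma\in(0,1)$ and $\eta\ge h^p$. Suppose that $|w^\pm-u^\eps|\le\eta$ on $\ol\cO_h$, and that for all $x\in\cO_h$ and $\mu\in\Delta_K$,
\begin{equation}\label{eq:test}
\cS^\mu[w^+](x)\le\eta\,(h+d(x))^{\gamma-2},\qquad
\cS^{\lambda^\eps(x)}[w^-](x)\ge-\eta\,(h+d(x))^{\gamma-2}.
\end{equation}
Then $u^\eps-C\eta\le\ul u_h^\eps\le u_h^\eps\le u^\eps+C\eta$ on $\ol\cO_h$, with $C$ and $h_0$ depending also on $\gamma$.
\end{Lemma}

\begin{proof}
On $\p\cO_h$ we have $|u^\eps-g|\le Cd\le Ch^p$, so $|w^\pm-g|\le C\eta$ there. Let $\psi$ be the barrier of Lemma \ref{lem:barrier}. The maximum principle in that lemma shows that $u_h^{\eps,\mu}-w^+-\eta(\psi+C)\le0$ for every feedback $\mu$, and that $w^--\ul u_h^\eps-\eta(\psi+C)\le0$. We conclude by Lemma \ref{lem:wp}.
\end{proof}

\section{Local performance of frozen relaxed controls}\label{sec:local}

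In this section, we compare $u^\eps$ with the reward of a constant relaxed control on small balls. The scheme plays no role here. We assume (H.\ref{H1}) and (H.\ref{H3}), and fix $\eps\in(0,1/c_0]$. All constants are independent of $\eps$.

We shall need the following interior form of the Evans--Krylov theorem, due to Safonov \cite{Saf}; see also \cite[Chapter 8]{CC} for equations without lower-order terms.

\begin{Lemma}\label{lem:safonov}
Let $F(y,\zeta)$ be defined for $y\in B_2(0)$ and $\zeta=(t,\xi,X)\in\R\times\R^n\times\mathbb S^n$. Suppose that $F$ is convex in $X$, that $\nu\operatorname{tr}Y\le F(y,t,\xi,X+Y)-F(y,t,\xi,X)\le\nu'\operatorname{tr}Y$ for $Y\ge0$, and that
\[
|F(y,0)|\le A,\quad|F(y,\zeta)-F(y,\zeta')|\le A|\zeta-\zeta'|,\quad|F(y,\zeta)-F(y',\zeta)|\le A(1+|\zeta|)|y-y'| .
\]
There is $\bar\beta=\bar\beta(n,\nu,\nu')\in(0,1)$ such that, for $\beta\in(0,\bar\beta)$, every solution $v\in C^{2,\beta}(\ol{B_2(0)})$ of $F(y,v,Dv,D^2v)=0$ satisfies $|v|_{2,\beta;B_1(0)}\le C(n,\nu,\nu',A,\beta)(1+|v|_{0;B_2(0)})$.
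\end{Lemma}

We decrease the exponent $\beta$ of Proposition \ref{prop:RZ} once and for all so that $\beta<\bar\beta(n,\nu,n\Lambda)$. Let $U$ be an extension of $u^\eps$ with $|U|_{2,\beta;\R^n}\le C$, and define
\[
G^\mu=-(\cL^\mu U+f^\mu),\qquad\mu\in\Delta_K .
\]
By \eqref{eq:dual}, \eqref{eq:hjbeps} and Proposition \ref{prop:RZ},
\begin{equation}\label{eq:G}
G^\mu\ge0\ \text{ in }\cO,\qquad G^{\lambda^\eps(y)}(y)=0\ \text{ for }y\in\cO,\qquad[G^\mu]_{\beta;\R^n}\le C .
\end{equation}
Fix an even probability density $\varphi\in C_c^\infty(B_1(0))$ which is positive on $\ol{B_{1/2}(0)}$. Put $\varphi_s=s^{-n}\varphi(\cdot/s)$ and $U_s=\varphi_s*U$. For $s\le1$ we have the usual bounds
\begin{equation}\label{eq:usual}
|U_s-U|_{0;\R^n}\le Cs^2,\qquad|U_s-U|_{2;\R^n}\le Cs^\beta,\qquad|U_s|_{3;\R^n}\le Cs^{\beta-1}.
\end{equation}

For the rest of this section, fix $x\in\cO$, $\mu\in\Delta_K$ and a dyadic number $\ell\le\min(d(x),\bar r)$. Here $\bar r\le1$ is a constant, depending only on $n,\nu,\Lambda$, which is chosen in the proof of Lemma \ref{lem:frozen}. We abbreviate $B_r=B_r(x)$ and write $\langle v\rangle_r$ for the mean of $v$ over $B_r$. For $s\le1$, dyadic $r\le\ell$ and $q\in\{1,2\}$, set
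\begin{equation}\label{eq:M}
m(s)=\big(\varphi_s*\max(G^\mu,0)\big)(x),\qquad
M_q(r)=\ell^{\beta-q}+\sum_{s\text{ dyadic},\ r\le s\le\ell}s^{-q}m(s).
\end{equation}
Then $1\le M_1\le M_2$, both are nonincreasing in $r$, and \eqref{eq:G} gives
\begin{equation}\label{eq:m}
|m(s)-G^\mu(x)|\le Cs^\beta\quad(s\le1),\qquad\langle G^\mu\rangle_s\le Cm(2s)\quad(2s\le\ell).
\end{equation}

The first lemma splits $U$ into a smooth part and a nonnegative remainder. The smooth part is the reward obtained by using $\mu$ until the state leaves $B_{16r}$ and acting optimally afterwards. The proof uses only linear theory and is given in Appendix \ref{appendix}.

\begin{Lemma}\label{lem:frozen}
For every dyadic $r\le\ell/32$ we can write $U=z+v$ on $\ol{B_{8r}}$, where $\cL^\mu z+f^\mu=0$, $v\ge0$, and
\[
\langle v\rangle_{8r}\le Cr^2m(32r),\qquad|z|_{q+2;B_{8r}}\le CM_q(r)\quad\text{for }1\le q\le p .
\]
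\end{Lemma}

This splitting controls the derivatives of $U_r$ and the residual of $U_r$ in the equation.

\begin{Lemma}\label{lem:moll}
For every dyadic $r\le\ell/32$ we have $|U_r|_{p+2;B_r}\le CM_p(r)$ and
\begin{equation}\label{eq:comm}
|\cL^\mu U_r(x)+f^\mu(x)+m(r)|\le
\begin{cases}Cr^{1+\beta},&p=1,\\ Cr^2M_1(r),&p=2.\end{cases}
\end{equation}
\end{Lemma}

\begin{proof}
On $B_r$ we have $U_r=\varphi_r*z+\varphi_r*v$. For $j\le p+2$,
\[
|D^j(\varphi_r*v)|\le Cr^{-j}\langle v\rangle_{8r}\le Cr^{-p}m(32r)\le CM_p(r),
\]
and the first claim follows from the bound on $z$.

Since $G^\mu\ge0$ on $B_r$, the expression in \eqref{eq:comm} equals $T[U]+f^\mu(x)-(\varphi_r*f^\mu)(x)$, where
\[
T[\phi]=\int\varphi_r(y-x)\Big[\big(a^\mu(x)-a^\mu(y)\big):D^2\phi+\big(b^\mu(x)-b^\mu(y)\big)\cdot D\phi-\big(c^\mu(x)-c^\mu(y)\big)\phi\Big]dy
\]
and $\phi$ and its derivatives are evaluated at $y$. Expand the coefficients and $f^\mu$ to first order at $x$, and replace $D^j\phi(y)$ by $D^j\phi(x)$. The terms linear in $y-x$ integrate to zero because $\varphi$ is even. For $p=1$ and $\phi=U$, the remaining terms are $O(r^{1+\beta})$.

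For $p=2$, the same expansion bounds the term with $f^\mu$ by $Cr^2$, and it gives $|T[z]|\le Cr^2|z|_{3;B_r}\le Cr^2M_1(r)$. In $T[v]$ we move all derivatives from $v$ to the kernels. The function $\varphi_r(y-x)(a^\mu(x)-a^\mu(y))$ has $C^2$ norm at most $Cr^{-n-1}$, and so do the other two kernels. Hence $|T[v]|\le Cr^{-1}\langle v\rangle_{8r}\le Cr\,m(32r)\le Cr^2M_1(r)$.
\end{proof}

We now estimate the loss $v$ of the frozen control in $C^{2,\beta}$. This is a local counterpart of \cite[Theorem 4.4]{RZ}. Because the control is constant, the estimate is uniform in $\eps$.

\begin{Proposition}\label{prop:stab}
For every dyadic $r\le\ell/32$ we have $[G^\mu]_{\beta;B_r}\le Cr^{p-\beta}M_p(r)$. In particular, if $\mu=\lambda^\eps(x)$, then
\begin{equation}\label{eq:decay}
m(s)\le C(s/r)^\beta\,r^pM_p(r)\qquad\text{for all }s\le r .
\end{equation}
\end{Proposition}

\begin{proof}
Let $U=z+v$ be as in Lemma \ref{lem:frozen}, and put $Q=r^pM_p(r)$, so that $\langle v\rangle_{8r}\le Cr^2Q$. For $\mu'\in\Delta_K$ let $\chi^{\mu'}=\cL^{\mu'}z+f^{\mu'}$. Then $\chi^\mu=0$, and \eqref{eq:hjbeps} becomes
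\begin{equation}\label{eq:v}
\max_{\mu'\in\Delta_K}\big(\cL^{\mu'}v+\chi^{\mu'}\big)=0\quad\text{in }B_{8r}.
\end{equation}
The functions $\chi^{\mu'}$ may be much larger than $Q$ in absolute value. We claim, however, that
\begin{equation}\label{eq:chi}
\chi^{\mu'}(y)+r\sup_{B_{8r}}|D\chi^{\mu'}|\le CQ\qquad\text{for all }y\in B_{4r},\ \mu'\in\Delta_K .
\end{equation}

To prove this, write $\chi=\chi^{\mu'}$. Lemma \ref{lem:frozen} gives $|\chi|_{p;B_{8r}}\le CM_p(r)$. For both values of $p$, it follows that
\begin{equation}\label{eq:affine}
|D\chi-D\chi(x)|\le CQ/r\quad\text{in }B_{8r}.
\end{equation}
Choose a unit vector $e$ with $e\cdot D\chi(x)=|D\chi(x)|$, and let $y_0=x+6re$. By the bound on the mean of $v$, there is a constant $C_1$ such that $v\le C_1r^2Q$ at some point of $B_{r/2}(y_0)$. Since $v\ge0$, the function $v+2C_1Q|\cdot-y_0|^2$ attains its minimum over $\ol{B_r(y_0)}$ at an interior point $y_1$. At that point,
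\[
D^2v\ge-4C_1QI_n,\qquad|Dv|\le4C_1rQ,\qquad0\le v\le2C_1r^2Q .
\]
Hence \eqref{eq:v} gives $\chi(y_1)\le-\cL^{\mu'}v(y_1)\le CQ$. For $y\in B_{4r}$ we have $e\cdot(y_1-y)\ge r$, so \eqref{eq:affine} implies $\chi(y_1)\ge\chi(y)+r|D\chi(x)|-CQ$. Together with \eqref{eq:affine}, this proves \eqref{eq:chi}.

By \eqref{eq:G} and \eqref{eq:chi}, we have $\cL^{\lambda^\eps(y)}v(y)=-\chi^{\lambda^\eps(y)}(y)\ge-CQ$ for $y\in B_{4r}$. The local maximum principle \cite[Theorem 9.20]{GT} therefore yields
\[
\sup_{B_{2r}}v\le C\big(\langle v\rangle_{4r}+r^2Q\big)\le Cr^2Q .
\]
Thus $\tilde v(y)=v(x+ry)/(r^2Q)$ is bounded by $C$ on $B_2(0)$. It solves $F(y,\tilde v,D\tilde v,D^2\tilde v)=0$ with
\[
F(y,t,\xi,X)=\max_{\mu'\in\Delta_K}\Big(a^{\mu'}:X+rb^{\mu'}\cdot\xi-r^2c^{\mu'}t+Q^{-1}\chi^{\mu'}\Big)(x+ry).
\]

We check the hypotheses of Lemma \ref{lem:safonov}. The function $F$ is convex, uniformly elliptic and Lipschitz in $\zeta=(t,\xi,X)$. From $\chi^\mu=0$ and \eqref{eq:chi} we get $0\le F(y,0)\le C$. Suppose that $\mu'$ attains the maximum at $(y,\zeta)$. Comparison with $\mu$ shows that $\chi^{\mu'}(x+ry)\ge-CQ|\zeta|$, so \eqref{eq:chi} gives $r\sup_{B_{8r}}|D\chi^{\mu'}|\le CQ(1+|\zeta|)$. Using the same $\mu'$ at $(y',\zeta)$, we obtain
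\[
F(y,\zeta)-F(y',\zeta)\le C(1+|\zeta|)|y-y'| ,
\]
and the roles of $y$ and $y'$ can be exchanged.

Lemma \ref{lem:safonov} now gives $|\tilde v|_{2,\beta;B_1(0)}\le C$. Since $G^\mu=-\cL^\mu v$, we conclude that $[G^\mu]_{\beta;B_r}\le Cr^{-\beta}Q$. If $\mu=\lambda^\eps(x)$, then $G^\mu(x)=0$, and \eqref{eq:decay} follows.
\end{proof}

\section{Error estimates uniform in the exploration parameter}\label{sec:uniform}

In this section, we construct the test functions required by Lemma \ref{lem:compare} and prove \eqref{eq:intro}. We assume (H.\ref{H1})--(H.\ref{H3}), keep the notation of Section \ref{sec:local}, and set
\[
\delta(r)=r\quad\text{if }p=1,\qquad\qquad\delta(r)=r^2\log(1/r)\quad\text{if }p=2 .
\]
We first record a crude bound, which follows from \eqref{eq:cons1} and \eqref{eq:usual}:
\begin{equation}\label{eq:crude}
|\cS^\mu[U_s](x)+G^\mu(x)|\le Cs^\beta\qquad\text{for }x\in\cO_h,\ h\le s\le1 .
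\end{equation}

Let $r_*\le\bar r$ and $R\le r_*/32$ be dyadic. Unless another range is shown, sums over $s$ run over the dyadic numbers in $[R,r_*]$. Define
\[
\omega_s=(R/s)^p+\delta(R)s^{1/2-p},\qquad\kappa_s=\frac{\omega_s}{\sum_{s'}\omega_{s'}},\qquad V=\sum_s\kappa_sU_s .
\]
The normalizing sum lies between $1$ and an absolute constant. Summing geometric series, and counting the scales when $p=2$, we find that
\begin{equation}\label{eq:moments}
\sum_s\kappa_ss^2\le C\delta(R),\qquad\sum_{s\ge t}\kappa_ss^\beta\le C\delta(R)t^{\beta-2}\quad(R\le t\le1),
\end{equation}
and that $\sum_s\kappa_ss^{1+\beta}\le C\delta(R)$ if $p=1$.

Given $x\in\cO_h$ and $\mu\in\Delta_K$, let $\ell$ be the largest dyadic number not exceeding $\min(d(x),r_*)$. Define $m$ and $M_q$ by \eqref{eq:M}, and put $\bar m=\sum_s\kappa_sm(s)\ge0$. If $R\le\ell$, the two parts of $\omega_s$ give, respectively,
\begin{align}
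R^pM_p(R)&\le C\bar m+R^p\ell^{\beta-p},\label{eq:abs1}\\
\delta(R)M_1(R)&\le Cr_*^{1/2}\bar m+\delta(R)\ell^{\beta-1}\qquad\text{if }p=2 .\label{eq:abs2}
\end{align}
None of the constants so far depends on $r_*$ or $R$.

\begin{Proposition}\label{prop:mix}
There are constants $r_*$ and $N\ge2\Lambda$, depending only on $n,\nu,\Lambda,\theta,\cO$, with the following property. For every dyadic $R\in[Nh,r_*/32]$ we have $|V-U|\le C\delta(R)$ and
\begin{equation}\label{eq:mix}
|\cS^\mu[V](x)+\bar m|\le\tfrac12\bar m+C\delta(R)\,(h+d(x))^{\beta-2}\qquad\text{for all }x\in\cO_h,\ \mu\in\Delta_K .
\end{equation}
\end{Proposition}

\begin{proof}
The first claim follows from \eqref{eq:usual} and \eqref{eq:moments}. For the second, note that
\[
\cS^\mu[V](x)+\bar m=\sum_s\kappa_s\big(\cS^\mu[U_s](x)+m(s)\big),
\]
and put $t=\max(R,\ell/32)$. By \eqref{eq:crude}, \eqref{eq:m} and \eqref{eq:moments}, the terms with $s>\ell/32$ contribute at most $C\delta(R)t^{\beta-2}$ in absolute value.

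If there are other terms, then $\ell=32t\ge32R$. In this case $d(x)\ge\Lambda h$, and \eqref{eq:consp} applies. By Lemma \ref{lem:moll} and the monotonicity of $M_q$, these terms contribute at most
\[
Ch^pM_p(R)+\begin{cases}C\delta(R),&p=1,\\ C\delta(R)M_1(R),&p=2.\end{cases}
\]
Using $h\le R/N$, \eqref{eq:abs1} and \eqref{eq:abs2}, we arrive at
\[
|\cS^\mu[V](x)+\bar m|\le C\big(N^{-p}+r_*^{1/2}\big)\bar m+C\delta(R)t^{\beta-2},
\]
where $C$ is independent of $N$ and $r_*$. We fix these two constants so that the coefficient of $\bar m$ is at most $1/2$. Then $t\ge c(h+d(x))$, which proves \eqref{eq:mix}.
\end{proof}

We can now state and prove the main result.

\begin{Theorem}\label{thm:main}
Suppose (H.\ref{H1}) and (H.\ref{H2}) hold. There are $C$ and $h_0$, depending only on $n,\nu,\Lambda,\theta,\cO$, such that for $h\le h_0$ the solutions of \eqref{eq:hjb} and \eqref{eq:scheme} satisfy
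\begin{equation}\label{eq:main}
\max_{\ol\cO_h}|u_h-u|\le\begin{cases}Ch,&p=1,\\ Ch^2\log(1/h),&p=2.\end{cases}
\end{equation}
If (H.\ref{H3}) also holds, then for all $\eps\in(0,1/c_0]$ we have, with the same constants,
\begin{equation}\label{eq:maineps}
u^\eps-C\delta(h)\le\ul u_h^\eps\le u_h^\eps\le u^\eps+C\delta(h)\quad\text{on }\ol\cO_h .
\end{equation}
\end{Theorem}

\begin{proof}
It suffices to prove \eqref{eq:maineps}. Indeed, we may then take $H(z)=\log\sum_ke^{z_k}$ and let $\eps\to0$, using Proposition \ref{prop:RZ} and Lemma \ref{lem:wp}.

Let $r$ be the dyadic number in $[h,2h)$, and let $R=N_1r$, where $N_1\ge N$ is a power of $2$ to be chosen below. We take $h_0$ so small that $R\le r_*/32$. Define
\[
w^+=V,\qquad w^-=2U_r-V .
\]
By \eqref{eq:usual} and Proposition \ref{prop:mix}, we have $|w^\pm-U|\le C\delta(R)$ and $\cS^\mu[w^+]\le C\delta(R)(h+d)^{\beta-2}$ for all $\mu$.

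To treat $w^-$, fix $x\in\cO_h$ and take $\mu=\lambda^\eps(x)$. We claim that
\begin{equation}\label{eq:base}
|\cS^\mu[U_r](x)|\le CN_1^{-\beta}\bar m+C\delta(R)(h+d(x))^{\beta-2},
\end{equation}
with $C$ independent of $N_1$. If $\ell<32R$, then $h+d(x)\le CR$. Since $G^\mu(x)=0$, \eqref{eq:crude} bounds the left-hand side by $CR^\beta\le CR^2(h+d(x))^{\beta-2}$, and \eqref{eq:base} holds.

If $\ell\ge32R$, then \eqref{eq:consp} and Lemma \ref{lem:moll} give
\[
|\cS^\mu[U_r](x)|\le m(r)+Cr^pM_p(r)\le Cr^pM_p(r).
\]
We apply \eqref{eq:decay} on the ball $B_R$. Since $\beta<p$,
\begin{align*}
r^pM_p(r)&=r^pM_p(R)+\sum_{s\text{ dyadic},\ r\le s<R}(r/s)^pm(s)\\
&\le\Big(N_1^{-p}+C\sum_{s\text{ dyadic},\ r\le s<R}(r/s)^p(s/R)^\beta\Big)R^pM_p(R)\le CN_1^{-\beta}R^pM_p(R).
\end{align*}
Now \eqref{eq:base} follows from \eqref{eq:abs1} and $\ell\ge c(h+d(x))$.

Combining \eqref{eq:base} with \eqref{eq:mix}, we obtain
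\[
\cS^\mu[w^-](x)=2\cS^\mu[U_r](x)-\cS^\mu[V](x)\ge\big(\tfrac12-CN_1^{-\beta}\big)\bar m-C\delta(R)(h+d(x))^{\beta-2}.
\]
Fix $N_1$ so that the coefficient of $\bar m$ is nonnegative. Then $\delta(R)\le C\delta(h)$, and Lemma \ref{lem:compare} with $\gamma=\beta$ and $\eta=C\delta(h)$ gives \eqref{eq:maineps}.
\end{proof}

\begin{Remark}
The powers of $h$ in \eqref{eq:main} cannot be raised, since they are already the exact orders of the upwind and central schemes for linear equations with smooth solutions.

As $C$ does not depend on $K$, \eqref{eq:main} extends to an arbitrary action set, provided that (H.\ref{H1}) and (H.\ref{H2}) hold for all actions and the weights $\pi_k$ are bounded for each fixed $h$. To see this, choose finite sets of actions whose coefficients and weights become dense in the supremum norm on $\ol\cO$ and $\ol\cO_h$. The corresponding solutions are bounded in $C^{2,\beta}(\ol\cO)$ and on $\ol\cO_h$, respectively. Along a subsequence they converge to the unique solutions of the full equation and the full scheme.
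\end{Remark}

\section{Convergence analysis for a fixed exploration parameter}\label{sec:fixed}

So far, we have used the regularized problem only through the representation \eqref{eq:dual} and the properties \eqref{eq:G}, which also hold at $\eps=0$ with a measurable feedback. In this section, the smoothness of $H_\eps$ is essential. We assume that $\nabla^2H$ is bounded and Lipschitz continuous, as it is for the entropy reward, and we allow constants to depend also on $K$ and $H$.

The function $u^\eps$ is smooth below a length scale which is a power of $\eps$. The mixture is therefore needed only above that scale, and the number of scales no longer depends on $h$.

\begin{Theorem}\label{thm:eps}
Suppose (H.\ref{H1})--(H.\ref{H3}) hold with $p=2$, and $\nabla^2H$ is bounded and Lipschitz continuous. Then for all $h\le h_0$ and $\eps\in(0,1/c_0]$,
\[
|u_h^\eps-u^\eps|+|\ul u_h^\eps-u^\eps|\le Ch^2\log\frac{2}{\max(h,\eps)}\quad\text{on }\ol\cO_h ,
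\]
where $C$ and $h_0$ are independent of $\eps$.
\end{Theorem}

\begin{proof}
In view of Theorem \ref{thm:main}, it suffices to prove the bound $Ch^2\log(2/\eps)$. Put $\gamma=\beta/2$, and let $R$ be the largest dyadic number not exceeding $\eps^{4/\beta^2}r_*/32$. Then $R^\gamma\le\eps^{2/\beta}$ and $\log(1/R)\le C\log(2/\eps)$. Let $N_2\ge N$ be a constant to be chosen below. If $R<N_2h$, then $\log(1/h)\le C\log(2/\eps)$, and Theorem \ref{thm:main} gives the result. We therefore assume $R\ge N_2h$.

Fix $x\in\cO_h$ and $\mu\in\Delta_K$. Let $\ell$ and $\bar m$ be as in Section \ref{sec:uniform}, and put $t=\eps^{1/\beta}\ell\le\ell$. We first show that
\begin{equation}\label{eq:smooth}
|U|_{4;B_{t/2}}\le Ct^{\beta-2},\qquad|U|_{4,\beta;B_{t/2}}\le Ct^{-2}.
\end{equation}
Let $P$ be the quadratic Taylor polynomial of $U$ at $x$, and let $Z=(\bL U+\bff)(x)$. The function $\tilde u(y)=t^{-2-\beta}(U-P)(x+ty)$ is bounded by $C$ in $C^{2,\beta}(\ol{B_1(0)})$. It solves $\tilde H(\tilde\bL\tilde u+\tilde\bff)=0$, where $\tilde\bL$ has the coefficients $(a_k,tb_k,t^2c_k)(x+ty)$, and
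\[
\tilde H(\zeta)=t^{-\beta}H_\eps(Z+t^\beta\zeta),\qquad\tilde\bff(y)=t^{-\beta}\big((\bL P+\bff)(x+ty)-Z\big).
\]
These coefficients and $\tilde\bff$ are bounded by $C$ in $C^{2,\beta}$. The gradient $\nabla\tilde H$ takes values in $\Delta_K$. Since $t^\beta\le\eps$, the Hessian $\nabla^2\tilde H$ is bounded and Lipschitz continuous, uniformly in $\eps$.

The difference quotients of $\tilde u$ thus solve linear uniformly elliptic equations whose coefficients and right-hand sides are bounded in $C^\beta$. Interior Schauder estimates bound $\tilde u$ in $C^{3,\beta}$ on $B_{3/4}(0)$. The differentiated equation then has data bounded in $C^{1,\beta}$, which gives $|\tilde u|_{4,\beta;B_{1/2}(0)}\le C$. Scaling back proves \eqref{eq:smooth}.

Next, we claim that the mollification $U_h=\varphi_h*U$ satisfies
\begin{equation}\label{eq:base2}
|\cS^\mu[U_h](x)+G^\mu(x)|\le C_2(h/R)^2\,\bar m+Ch^2(h+d(x))^{\gamma-2},
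\end{equation}
with $C_2$ independent of $N_2$. If $t\le8\Lambda h$, then $h+d(x)\le C\eps^{-1/\beta}h$. Hence
\[
h^2(h+d(x))^{\gamma-2}\ge c\,h^\gamma\eps^{2/\beta}\ge c\,h^\gamma R^\gamma\ge c\,h^\beta,
\]
and \eqref{eq:base2} follows from \eqref{eq:crude}.

Suppose now that $t>8\Lambda h$. By \eqref{eq:consp} and the evenness of $\varphi$, the left-hand side of \eqref{eq:base2} is at most $Ch^2|U|_{4;B_{2h}}$. If $t\le32R$, then \eqref{eq:smooth} gives $|U|_{4;B_{2h}}\le CR^\gamma t^{\gamma-2}$. If $t>32R$, then \eqref{eq:smooth}, Lemma \ref{lem:moll} and \eqref{eq:abs1} give
\[
|U|_{4;B_{2h}}\le|U_R|_{4;B_R}+CR^\beta t^{-2}\le CR^{-2}\bar m+C\ell^{\beta-2}+CR^\gamma t^{\gamma-2}.
\]
Since $R^\gamma t^{\gamma-2}\le\ell^{\gamma-2}$ and $\ell\ge c(h+d(x))$, we obtain \eqref{eq:base2} in both cases.

Finally, choose $N_2$ with $N_2^2\ge4C_2$, so that $\vartheta=4C_2(h/R)^2\le1$, and set
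\[
w^+=(1-\vartheta)U_h+\vartheta V,\qquad w^-=(1+\vartheta)U_h-\vartheta V .
\]
We combine \eqref{eq:base2} with \eqref{eq:mix} and \eqref{eq:G}. In the upper bound for $\cS^\mu[w^+]$, the coefficient of $\bar m$ is at most $\vartheta/4-\vartheta/2\le0$. In the lower bound for $\cS^{\lambda^\eps(x)}[w^-]$, it is at least $\vartheta/2-(1+\vartheta)\vartheta/4\ge0$. Moreover, $\vartheta\delta(R)=4C_2h^2\log(1/R)$. Hence \eqref{eq:test} holds with $\eta=Ch^2\log(1/R)$, and $|w^\pm-U|\le\eta$. Lemma \ref{lem:compare} completes the proof.
\end{proof}

We turn to the feedback computed by the scheme, namely $\lambda_h^\eps=\nabla H_\eps(\bL^hu_h^\eps+\bff)$. Let $X$ be the Markov chain on $\ol\cO_h$ which starts at $x$ and has the jump rates $\sum_k\lambda_k^\eps(y)\pi_k(y,y')$. Let $\tau$ be its hitting time of $\p\cO_h$, and let $\Gamma_t=\exp\big(-\int_0^t\sum_k(\lambda_k^\eps c_k)(X_s)\,ds\big)$.

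\begin{Theorem}\label{thm:feedback}
In the setting of Theorem \ref{thm:eps}, we have for all $x\in\cO_h$ that
\[
\mathbb E\Big[\int_0^\tau\Gamma_t\,|\lambda_h^\eps-\lambda^\eps|^2(X_t)\,dt\Big]\le C\,\frac{h^2}{\eps}\log\frac2{\max(h,\eps)} .
\]
\end{Theorem}

\begin{proof}
Let $\nabla^2H\le\Lambda_HI_K$. For $\mu\in\Delta_K$ and $z,\zeta\in\R^K$, \eqref{eq:dual} and Taylor's formula give
\[
\eps\rho(\mu)\ge\mu^T(z+\zeta)-H_\eps(z+\zeta)\ge\mu^Tz-H_\eps(z)+\big(\mu-\nabla H_\eps(z)\big)^T\zeta-\frac{\Lambda_H}{2\eps}|\zeta|^2 .
\]
We maximize over $\zeta$, and take $\mu=\lambda^\eps$ and $z=\bL^hu_h^\eps+\bff$. Since $H_\eps(z)=0$, the definition of $\ul u_h^\eps$ yields
\[
-(\lambda^\eps)^T\bL^h(u_h^\eps-\ul u_h^\eps)=\eps\rho(\lambda^\eps)-(\lambda^\eps)^Tz\ge\frac{\eps}{2\Lambda_H}|\lambda_h^\eps-\lambda^\eps|^2\quad\text{in }\cO_h .
\]
As $u_h^\eps-\ul u_h^\eps\ge0$, Dynkin's formula and monotone convergence bound the expectation by $2\Lambda_H\eps^{-1}(u_h^\eps-\ul u_h^\eps)(x)$. The result follows from Theorem \ref{thm:eps}.
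\end{proof}

\begin{Remark}
No such estimate can hold for arbitrary optimal feedbacks at $\eps=0$, since the maximizer in \eqref{eq:hjb} may fail to be unique on an open set. Theorems \ref{thm:main} and \ref{thm:feedback} show that a small exploration parameter affects only the bound for the feedback. The bound for the value function remains uniform.
\end{Remark}

\section{Conclusions}

To our knowledge, these are the first error estimates which show that monotone schemes for uniformly elliptic HJB equations with variable coefficients attain their order of consistency: exactly for first-order schemes, and up to a logarithm for second-order schemes. The same bounds hold for the loss of the pre-computed feedback relaxed control in the discrete model. A positive exploration parameter removes the logarithm in $h$ and gives a rate for the computed feedback.

It remains open whether the logarithm is needed when $\eps=0$. It would also be natural to extend the method to parabolic equations and to piecewise constant policies. Degenerate equations and Isaacs equations seem to require other ideas, since our proof uses both interior regularity and the sign of $G^\mu$.

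\appendix
\section{Proofs of technical results}\label{app}\label{appendix}

\begin{proof}[Proof of Lemma \ref{lem:barrier}]
Let $\psi_0=A-e^{\alpha x_1}$, where $\alpha=2\Lambda/\nu$ and $A=\max_{\ol\cO}e^{\alpha x_1}$. Then $\psi_0\ge0$ and $\cL_k\psi_0\le-c$ on $\ol\cO$. By \eqref{eq:cons1}, we have $\cL_k^h\psi_0\le-c/2$ for small $h$.

Let $\varrho\in C^2(\R^n)$ have finite $C^2$ norm, agree with the signed distance near $\p\cO$, and be comparable to $d$ on $\ol\cO$. Put $t=Lh+\varphi_h*\varrho$, where $\varphi$ is the mollifier of Section \ref{sec:local}, $L$ is a large constant, and $h\le1/L$. Then $|t|_{2;\R^n}\le C$ and $|t|_{3;\R^n}\le C/h$. For $x\in\ol\cO$, the function $t$ is comparable to $Lh+d(x)$ on $\ol{B_h(x)}$. All these bounds are independent of $L$. It follows that
\[
|t^\gamma|_{3;B_h(x)}\le C\big(t(x)^{\gamma-3}+h^{-1}t(x)^{\gamma-1}\big).
\]
A direct computation and \eqref{eq:cons1} now give
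\[
\cL_k^h(t^\gamma)\le t^{\gamma-2}\big(-\gamma(1-\gamma)\nu|Dt|^2+C/L+Ct\big)\quad\text{in }\cO_h .
\]
For small $h$ we have $|Dt|\ge1/2$ in a fixed neighbourhood of $\p\cO$. We can therefore fix $L$ and $t_0>0$ such that the bracket is at most $-c$ wherever $t\le t_0$. Consequently $\cL_k^h(t^\gamma)\le-c(h+d)^{\gamma-2}+C$ in all of $\cO_h$. A positive linear combination of $t^\gamma$ and $\psi_0$ is the required barrier $\psi$.

Let $\mu$ and $\phi$ be as in the second claim, and let $\eta>0$. Then $\sum_k\mu_k\cL_k^h(\phi-\eta\psi)>0$ in $\cO_h$. Since $\pi_k,c_k\ge0$, the function $\phi-\eta\psi$ cannot attain a positive maximum in $\cO_h$. Hence $\phi\le\eta\psi$, and we let $\eta\to0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:wp}]
By the maximum principle, the square linear system defining $u_h^{\eps,\mu}$ is injective, and hence uniquely solvable. Its solution depends continuously on $\mu$, which ranges over a compact set. Choose $\mu$ to maximize $\sum_xu_h^{\eps,\mu}(x)$, and let $\mu'(x)$ maximize $\cS^{\mu'}[u_h^{\eps,\mu}](x)$ over $\mu'\in\Delta_K$. This maximum is nonnegative, so $u_h^{\eps,\mu}\le u_h^{\eps,\mu'}$. By the choice of $\mu$, the two functions coincide. In view of \eqref{eq:dual}, they solve \eqref{eq:schemeeps}.

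Conversely, any solution of \eqref{eq:schemeeps} dominates every $u_h^{\eps,\mu}$ by the maximum principle, and it equals one of them by \eqref{eq:dual}. This proves uniqueness and the formula for $u_h^\eps$. Finally, $0\le-\eps\rho\le c_0\eps$, and comparison with the barrier for $\gamma=1/2$ gives $0\le u_h^{\eps,\mu}-u_h^{0,\mu}\le Cc_0\eps$ for every $\mu$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:frozen}]
For dyadic $s\le\ell/2$, let $z_s\in C^{2,\beta}(\ol{B_s})\cap C^{p+2}(B_s)$ solve
\[
\cL^\mu z_s+f^\mu=0\quad\text{in }B_s,\qquad z_s=U\quad\text{on }\p B_s ;
\]
see \cite[Theorems 6.14 and 6.17]{GT}. The function $v_s=U-z_s$ vanishes on $\p B_s$ and satisfies $\cL^\mu v_s=-G^\mu\le0$. Hence $v_s\ge0$.

We first estimate the mean of $v_s$. Write $\cL^\mu\phi=\operatorname{div}(a^\mu D\phi)+\tilde b\cdot D\phi-c^\mu\phi$, where $|\tilde b|\le C$. By Poincar\'e's inequality, we can fix $\bar r$ so that the associated bilinear form is bounded below by $\frac\nu2\|D\phi\|_{L^2}^2$ on $H_0^1(B_s)$ for all $s\le\bar r$. The adjoint problem
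\[
\operatorname{div}(a^\mu D\zeta-\tilde b\zeta)-c^\mu\zeta=-1,\qquad\zeta\in H_0^1(B_s),
\]
then has a weak solution. After rescaling to the unit ball, the energy estimate and the global bound for weak solutions \cite[Theorem 8.15]{GT} give $|\zeta|\le Cs^2$. Testing with $v_s$ and using \eqref{eq:m}, we obtain
\begin{equation}\label{eq:L1}
\langle v_s\rangle_s=\langle\zeta G^\mu\rangle_s\le Cs^2m(2s).
\end{equation}

Next, let $s\le\ell/4$. The function $z_s-z_{2s}=v_{2s}-v_s$ solves the homogeneous equation in $B_s$ and equals $v_{2s}\ge0$ on $\p B_s$. Thus $0\le z_s-z_{2s}\le v_{2s}$ in $B_s$. By \eqref{eq:L1} and the local maximum principle \cite[Theorem 9.20]{GT}, it is at most $Cs^2m(4s)$ on $B_{3s/4}$. The rescaled interior Schauder estimates then give
\begin{equation}\label{eq:step}
|z_s-z_{2s}|_{q+2;B_{s/2}}\le Cs^{-q}m(4s),\qquad1\le q\le p .
\end{equation}

It remains to treat the largest ball. Let $P$ be the quadratic Taylor polynomial of $U$ at $x$, and let $E=\cL^\mu P+f^\mu$. Then $|E|_{p,\theta;B_\ell}\le C$ and $E(x)=-G^\mu(x)$. By \eqref{eq:m}, we have $|E|\le m(\ell)+C\ell^\beta$ on $B_\ell$. The function $z_{\ell/2}-P$ satisfies $\cL^\mu(z_{\ell/2}-P)=-E$, and it is bounded by $C\ell^{2+\beta}$ on $\p B_{\ell/2}$. The maximum principle bounds it by $C\ell^2(m(\ell)+\ell^\beta)$ in $B_{\ell/2}$. The rescaled Schauder estimates and $|P|_{2;B_\ell}\le C$ now yield
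\begin{equation}\label{eq:top}
|z_{\ell/2}|_{q+2;B_{\ell/4}}\le C\ell^{-q}\big(m(\ell)+\ell^\beta\big),\qquad1\le q\le p .
\end{equation}

Take $z=z_{16r}$ and $v=v_{16r}$. The bound on $\langle v\rangle_{8r}$ follows from \eqref{eq:L1}. The bound on $z$ follows by adding \eqref{eq:top} to the sum of \eqref{eq:step} over the dyadic $s$ with $16r\le s\le\ell/4$.
\end{proof}

\end{document}
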